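\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{teor}{Theorem}[subsection]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{cor}[teor]{Corollary}
\newtheorem{lema}[teor]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[teor]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\scan}{\operatorname{sc}}

\begin{document}
\title{Metric approximation theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A metric form of the approximation theorem for iterated and relative loop spaces is proved. For a connected finite complex $X$, the $L$-Lipschitz maps in $\Omega^N\Sigma^NX$ deform, all at once, to configurations of little cubes of side comparable to $1/L$. We then determine, up to logarithmic factors, the least Lipschitz constant needed to represent each mod 2 homology class. Each application of the Dyer--Lashof operation $Q_i$ to a generator costs a factor $2^{1/(N-i)}$. As a consequence, for $m>N$ the $L$-Lipschitz maps $S^N\to S^m$ carry a subspace of $H_*(\Omega^NS^m;\mathbb F_2)$ of dimension $2^{(1+o(1))(\log_2L)^N}$.
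\end{abstract}

\section{Introduction}

This paper determines how steep the maps in a family must be if the family is to represent a given homology class of an iterated loop space. For a class $h$, let $\lambda(h)$ be the least Lipschitz constant of a cycle representing it. We compute $\lambda(h)$ for every $h\in H_*(\Omega^N\Sigma^NX;\mathbb F_2)$, where $X$ is a connected finite complex. The error is a power of $\log\lambda(h)$, with constants that do not depend on the degree of $h$. For a sphere $S^m$ with $m>N$, the homology of $\Omega^NS^m$ is polynomial on classes $z=Q_1^{a_1}\cdots Q_{N-1}^{a_{N-1}}x$, and the answer is
$$
\lambda(z_1\cdots z_k)\approx\Big(\sum_j s(z_j)^N\Big)^{1/N},\qquad s(z)=\prod_{i=1}^{N-1}2^{a_i/(N-i)}.
$$
A sum of distinct monomials costs as much as its most expensive term. For example, $Q_1^ax\in H_*(\Omega^3S^m)$ costs about $2^{a/2}$. Its usual little cubes representative costs $2^a$, while its degree alone only forces $2^{a/3}$.

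May's approximation theorem \cite{Ma72} identifies $\Omega^N\Sigma^NX$ with the free algebra $C^NX$ over the little cubes operad, and Cohen computed its homology in \cite{CLM76}. Vieira \cite{Vi18} proved the relative version for Voronov's Swiss-cheese operad \cite{Vo99}, on the way to a recognition principle for relative loop spaces. These theorems concern homotopy types only. We first show that the little cubes model also remembers the metric: Lipschitz constants correspond to the reciprocals of the sides of the cubes (Theorem \ref{approx}). We then find how large the cubes can be in a given homology class. The upper bound comes from folding long thin boxes, and the lower bound from bending the hyperplanes that define the Fox--Neuwirth cells. The results are Theorem \ref{main}, the asymptotic law in Corollary \ref{weyl}, and the Swiss-cheese version in Theorem \ref{rel}.

The problem goes back to Gromov. He proved that, for a simply connected target, homology classes of degree $d$ in the space of loops appear at length comparable to $d$, and he asked what happens for domains of higher dimension \cite{Gr78}, \cite[7.3, 7.20]{Gr99}. Elliott studied loop space classes with iterated integrals \cite{El20}. Block, Manin and Weinberger \cite{BMW25} restate the question of the level at which a given class is born. For domains of dimension at least two, their theorems concern how long cycles take to die, one degree at a time. The corresponding question for configurations of hard balls is raised in \cite{Gr17}, and is studied in \cite{BBK14,Al17,AKM21}.

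The closest model for our answer is Guth's estimate of the minimax volumes of towers of Steenrod squares in spaces of cycles \cite{Gu09}, which has similar exponents and an $\epsilon$ loss in them. Our use of grids at several scales is adapted from his construction, although here it gives the lower bound. The folds are relatives of the snake maps of \cite{Gu07}. Reducing to finitely many local models and inducting over skeleta is a standard method in quantitative topology, as in \cite{CDMW18}.

We do not remove the logarithmic factors, and we compute only with mod 2 coefficients. Theorem \ref{approx} is a statement about spaces and has neither restriction. The case of $\Omega^NS^N$ is not covered.

Section 2 fixes notation and recalls scanning and Cohen's basis. Section 3 compares Lipschitz maps with hard cubes. Sections 4 and 5 prove the upper and lower bounds, and section 6 combines them.

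\section{Lipschitz loop spaces and configurations}

In 2.1 the Lipschitz filtration is defined, in 2.2 the configuration spaces, and in 2.3 the size of a homology class.

Homology has coefficients in $\mathbb F_2$, logarithms are to base 2, and Euclidean spaces have the sup norm. A set is \textit{$\eta$-separated} if its points are at mutual distance at least $\eta$. The letter $\kappa$ denotes a large constant that depends only on $N$ and the target, and it may change from line to line. For $a,b\geq1$ we write
$$
a\lesssim b\quad\text{if}\quad a\leq\kappa\, b\,(\log 2b)^{\kappa}.
$$
This relation is transitive. We write $a\approx b$ if $a\lesssim b$ and $b\lesssim a$.

\subsection{The Lipschitz filtration}

\begin{defin}
Let $Y$ be a pointed compact polyhedron in a Euclidean space. A map $(I^N,\partial I^N)\to(Y,\ast)$ has \textit{type} $(L_1,\dots,L_N)$ if it is $L_j$-Lipschitz in the $j$-th variable for every $j$. The maps of type $(L,\dots,L)$ form a subspace $\Omega^N_LY\subset\Omega^NY$.

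A class $h\in H_*(\Omega^NY)$ has a given type if it comes from the homology of the space of maps of that type. We let $\lambda(h)$ be the infimum of the $L\geq1$ such that $h$ has type $(L,\dots,L)$.
\end{defin}

Using the ordinary Lipschitz constant changes $\lambda$ by a bounded factor. So does replacing $Y$ by a homotopy equivalent polyhedron or compact Riemannian manifold, because the equivalences can be chosen Lipschitz.

We fix a connected pointed finite simplicial complex $X$, and a polyhedron $Y$ identified with $\Sigma^NX$ by a based homotopy equivalence. We choose the equivalence so that the composite $X\times I^N\to Y$ is piecewise linear.

\subsection{Little cubes and scanning}

Let $\mathcal C^N$ be the little cubes operad and $C^N$ its monad. The approximation theorem says that $\alpha^N:C^NX\to\Omega^NY$ is a weak equivalence \cite{Ma72}.

\begin{defin}
The space of \textit{hard cubes} $C^N_LX\subset C^NX$ consists of the configurations in which every side of every cube has length $1/L$.
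\end{defin}

Clearly $\alpha^N(C^N_LX)\subset\Omega^N_{\kappa L}Y$.

For a bounded open set $W\subset\R^N$, let $\Conf(W)$ be the space of finite subsets of $W$ labelled by points of $X-\ast$. A point disappears when it leaves $W$ or when its label reaches $\ast$. More precisely, the $\eta$-separated configurations form a compact space in the vague topology of counting measures on $W\times(X-\ast)$, and $\Conf(W)$ is the colimit of these spaces as $\eta\to0$. Any compact family is therefore $\eta$-separated for some $\eta>0$.

Put $Y'=\Conf((-1,1)^N)$. The configurations with at most one point give a weak equivalence $Y\to Y'$ \cite{Se73}. A \textit{lattice cube} is a closed cube, of any dimension, of the standard cubical structure on $\R^N$. We write $S^\delta$ for the open $\delta$-neighborhood of a set $S$.

\begin{teor}[\cite{Mc75}, {\cite[Prop. 2]{Bo87}}]\label{scan}
Let $S$ be a lattice cube or its boundary, and let $0<\epsilon\leq\delta<1/4$. The scanning map
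$$
\scan:\Conf(S^\delta)\to\Map(S,Y'),\qquad \scan(P)(x)=\epsilon^{-1}(x-P)\cap(-1,1)^N,
$$
is a weak equivalence.
\end{teor}

\subsection{Homology operations and size}

For $N\geq2$ the homology of a $\mathcal C^N$-space has a commutative product, a bilinear bracket $[-,-]$, and operations $Q_i$ for $0\leq i\leq N-1$ \cite[III.1]{CLM76}. The bracket comes from the fundamental class of $\mathcal C^N(2)\simeq S^{N-1}$. The class $Q_ih$ is the image of $e_i\otimes h\otimes h$, where $e_i$ is a top cell of $S^i\subset S^{N-1}$. The operation $Q_i$ is additive for $i<N-1$, and $Q_{N-1}(g+h)=Q_{N-1}g+Q_{N-1}h+[g,h]$.

Choose a homogeneous basis $\mathcal V$ of $V=\tilde H_*(X)$, and a Hall basis of brackets for the free Lie algebra on $\mathcal V$. A \textit{word} is a class $u=Q_{N-1}^ab$, where $a\geq0$ and $b$ is in the Hall basis. Its \textit{length} $|u|$ is $2^a$ times the number of letters of $b$.

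\begin{teor}[{\cite[III.3]{CLM76}}]
For $N\geq2$, $H_*(\Omega^NY)$ is the polynomial algebra on the classes $z=Q_1^{a_1}\cdots Q_{N-2}^{a_{N-2}}u$, where $u$ is a word and $a_i\geq0$.
\end{teor}

\begin{defin}
The \textit{size} of a generator and of a monomial are
$$
s(z)=|u|\prod_{i=1}^{N-2}2^{a_i/(N-i)},\qquad s(z_1\cdots z_k)=\Big(\sum_js(z_j)^N\Big)^{1/N},
$$
where repeated factors are counted repeatedly. The size of a nonzero class is the largest size of a monomial occurring in it. For $N=1$ the homology is the tensor algebra on $V$, and the size of a monomial is its number of letters.
\end{defin}

Let $\mathcal F$ be the space of finite subsets of $\R^N$ labelled by the discrete set $\mathcal V$. It is a disjoint union of manifolds, and it is equivalent to the $\mathcal C^N$-space $\coprod_k\mathcal C^N(k)\times_{\Sigma_k}\mathcal V^k$. The number of points is called the \textit{weight}. Let $\mathcal F_L\subset\mathcal F$ consist of the 1-separated subsets of $[0,L-1]^N$. After rescaling, these are the centers of configurations of cubes of side $1/L$ in $I^N$.

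\begin{lema}\label{labels}
Up to a change of grading, there is an isomorphism $H_*(\mathcal F)\cong H_*(C^NX)$ that commutes with all the operations. It identifies the image of $H_*(\mathcal F_L)$ with the image of $H_*(C^N_LX)$.
\end{lema}

\textbf{Proof:} Represent the elements of $\mathcal V$ by cycles in $X$. The shuffle map gives a morphism
$$
\bigoplus_kC_*(\mathcal C^N(k))\otimes_{\Sigma_k}V^{\otimes k}\to C_*(C^NX)
$$
of algebras over the operad of chains on $\mathcal C^N$. Apart from the grading, its source is the chain complex of $\coprod_k\mathcal C^N(k)\times_{\Sigma_k}\mathcal V^k$. Filter by the number of cubes. The quotients of the filtration of $C^NX$ are $\mathcal C^N(k)_+\wedge_{\Sigma_k}X^{\wedge k}$ and $\Sigma_k$ acts freely, so the morphism is a quasi-isomorphism on each quotient. The same argument applies, compatibly, to the subspaces of cubes of side $1/L$. $\blacksquare$

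From now on we identify $H_*(\mathcal F)$, $H_*(C^NX)$ and $H_*(\Omega^NY)$, and write $F_L$ for the image of $H_*(\mathcal F_L)$.

\section{Lipschitz maps and hard cubes}

In 3.1 we show that homotopies of configurations can be extended from the boundary of a cube. In 3.2 this is used to invert scanning locally.

\subsection{Extending homotopies}

Fix a based map $\zeta:X\to X$ that is based homotopic to the identity and sends a neighborhood of $\ast$ to $\ast$. It acts on labels. The next lemma is a variant of the quasifibration argument of \cite{Mc75}.

\begin{lema}\label{lift}
Let $\sigma$ be a lattice cube of positive dimension and $0<\delta<1/4$. Put $W=\sigma^\delta$, $A=(\partial\sigma)^\delta$ and $A'=(\partial\sigma)^{\delta/2}$. Let $Z$ be a compact polyhedron, and let $a:Z\to\Conf(W)$ and $h:Z\times I\to\Conf(A)$ satisfy $h_0=a|_A$. Then there is $\tilde a:Z\times I\to\Conf(W)$ with $\tilde a_0=\zeta a$ and $\tilde a|_{A'}=\zeta h|_{A'}$.
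\end{lema}

\textbf{Proof:} Let $\rho$ be the distance to $\partial\sigma$, and let $E_t\subset\Conf(W)$ consist of the configurations contained in $\{\rho\geq t\}$. For $0<t<t'<\delta$ the inclusion $E_{t'}\subset E_t$ is a homotopy equivalence. Indeed, an isotopy that changes the distance of each coordinate to the nearest integer pushes $\{\rho\geq t\}$ onto $\{\rho\geq t'\}$ and preserves $W$.

Choose disjoint intervals $J_0>J_1>\dots>J_{\dim Z+1}$ in $(\delta/2,\delta)$. For each $z\in Z\times I$ and each $i$, some band $\{t'\leq\rho\leq t\}$ with $t'<t$ in $J_i$ misses $h(z)$. It then misses $\zeta h(z')$ for all $z'$ near $z$, because the band is compact and $\zeta$ kills all labels near $\ast$. So we can triangulate $Z$ and subdivide $I$ so finely that every closed product cell $e$ has a band, with values in $J_{\dim e}$, that misses $\zeta h(e)$. Let $t_e$ be the upper end of this band.

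We construct $\tilde a$ so that on each $e$ it is the union of $\zeta h\cap\{\rho<t_e\}$ and a map $e\to E_{t_e}$. If this holds for a face of $e$, then the condition for $e$ holds on that face, since the band of the face lies further from $\partial\sigma$. It holds on $Z\times 0$ for $\tilde a_0=\zeta a$.

Treat the prisms $e=\tau\times[p,p']$ in order of increasing $p$ and $\dim\tau$, and put $e'=\tau\times p'$. We are given a map to $E_{t_e}$ on the disc $\partial e-\operatorname{int}e'$. Adding the points of $\zeta h$ with $t_e\leq\rho<t_{e'}$ defines a map
$$
e'\times E_{t_{e'}}\to E_{t_e}.
$$
This is a homotopy equivalence, because $e'$ is contractible and the added labels can be moved to $\ast$ in the connected space $X$. On $\partial e'$ the given map comes from a map $\partial e'\to E_{t_{e'}}$. Hence the latter extends over $e'$ in such a way that the resulting map $\partial e\to E_{t_e}$ is nullhomotopic. Extend this map over $e$. $\blacksquare$

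\subsection{The approximation}

\begin{teor}[Metric approximation theorem]\label{approx}
There is a constant $\kappa$ with the following property. For every $L\geq1$, the inclusion $\Omega^N_LY\to\Omega^NY$ is homotopic to a composite
$$
\Omega^N_LY\longrightarrow C^N_{\kappa L}X\xrightarrow{\ \alpha^N\ }\Omega^NY.
$$
\end{teor}

\textbf{Proof:} \textit{Local models.} Choose $\eta_0>0$ and a retraction of the closed $\eta_0$-neighborhood of $Y$ onto $Y$. For a lattice cube $\sigma$, let $P_\sigma$ be the compact polyhedron of functions from the vertices of $\sigma$ to $Y$ whose image has diameter at most $\eta_0$. Multilinear interpolation followed by the retraction gives maps $f_\sigma:P_\sigma\to\Map(\sigma,Y)$. They are compatible with faces and with integer translations.

Rescale the domain of the maps in $\Omega^N_LY$ to $[0,M]^N$, for an integer $M\leq\kappa L$, so that they vary by at most $\eta_0$ on every lattice cube. Let $P$ be the compact polyhedron of functions $y:\Z^N\to Y$ that equal $\ast$ outside $(0,M)^N$ and restrict to an element of every $P_\sigma$. Write $f_y$ for the interpolation of $y$. By a linear homotopy followed by the retraction, the inclusion of $\Omega^N_LY$ factors up to homotopy through $y\mapsto f_y$. It suffices to treat this family, and we may compose it with $Y\to Y'$.

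\textit{Induction over skeleta.} Put $\delta_j=4^{-j-2}$ and scan with $\epsilon=\delta_N$. At stage $j$ we construct, for all lattice cubes of dimension at most $j$, maps $a_\sigma:P_\sigma\to\Conf(\sigma^{\delta_j})$ and homotopies $H_\sigma$ from $\scan a_\sigma$ to $f_\sigma$. They are to be compatible with faces and translations. Stage 0 is Theorem \ref{scan}.

Let $\sigma$ have dimension $j+1$, and use the notation of Lemma \ref{lift} with $\delta=\delta_j/2$. The data on the faces glue to a map $b:P_\sigma\to\Conf(A)$ and a homotopy $H_\partial$ from $\scan b$ to $f_\sigma|_{\partial\sigma}$. The glued configurations are uniformly separated, since two points of $A$ at distance less than $\delta$ lie in the $\delta_j$-neighborhood of a common face.

By Theorem \ref{scan} for $\sigma$, there are $a:P_\sigma\to\Conf(W)$ and a homotopy $G$ from $\scan a$ to $f_\sigma$. By the same theorem for $\partial\sigma$, there is a homotopy $h$ from $a|_A$ to $b$ such that $\scan h$ is homotopic, rel endpoints, to $G|_{\partial\sigma}$ followed by the reverse of $H_\partial$. Take $\tilde a$ from Lemma \ref{lift}, and let $a_\sigma$ be the restriction of $\tilde a_1$ to $\sigma^{\delta_{j+1}}$. For each cube $\tau$ of lower dimension, replace $a_\tau$ by the restriction of $\zeta a_\tau$, and precede $H_\tau$ by the homotopy from $\zeta$ to the identity. Consider the path
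$$
\scan\tilde a_1\simeq\scan\zeta a\simeq\scan a\simeq f_\sigma.
$$
On $\partial\sigma$ it is homotopic, rel endpoints, to the new $H_\partial$. By homotopy extension we can make it agree with $H_\partial$ there, and this gives $H_\sigma$. We make these choices once for each translation class of cubes.

\textit{Conclusion.} There are finitely many translation classes and each $P_\sigma$ is compact. Stage $N$ therefore gives, for $y\in P$, an $\eta$-separated configuration $a(y)$ in $\R^N$ and a homotopy from $\scan a(y)$ to $f_y$, where $\eta\in(0,1)$ is independent of $L$. Outside $[0,M]^N$ neither depends on $y$. Choose $t\in(0,1)$ so that the boundary of $[-t,M+t]^N$ contains no point of $a(y)$, and let $a'(y)$ be the part of $a(y)$ inside this cube.

Moving the other labels to $\ast$ gives a homotopy from $\scan a'(y)$ to $f_y$ on $R=[-2,M+2]^N$. On $\partial R$ this homotopy is a loop in $\Map(\partial R,Y')$ that does not depend on $y$. The loop is nullhomotopic because $Y'$ is $N$-connected, so the homotopy can be made constant on $\partial R$. Finally, decrease the scanning radius to a value $\epsilon'\leq\eta/2$. Then $\scan a'(y)$ is the image under $\alpha^N$ of the cubes of side $2\epsilon'$ centered at the points of $a'(y)$. Rescaling $R$ to $I^N$, we can arrange that their sides are $1/(\kappa L)$. $\blacksquare$

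\begin{cor}\label{FL}
If $h\in F_L$ then $\lambda(h)\leq\kappa L$. If $\lambda(h)<L$ then $h\in F_{\kappa L}$.
\end{cor}

\section{Upper bounds}

In this section $N\geq2$. In 4.1 we give the estimates that come directly from little cubes. In 4.2 the folding map is defined, and in 4.3 it is applied to iterated operations. The estimates for operations hold for every polyhedron $Y$.

\subsection{Products and brackets}

\begin{lema}\label{easy}
We have $\lambda(g+h)\leq\max(\lambda(g),\lambda(h))$, $\lambda([g,h])\leq\lambda(g)+\lambda(h)$, $\lambda(Q_ih)\leq2\lambda(h)$ and $\lambda(h_1\cdots h_k)\leq2(\sum_j\lambda(h_j)^N)^{1/N}$.
\end{lema}

\textbf{Proof:} The first inequality is clear. Let $o$ be the center of $I^{i+1}$, let $v\in\R^{i+1}$ have norm 1, and let $a,b>0$ satisfy $a+b=1$. The cubes of sides $a$ and $b$ centered at $o+bv/2$ and $o-av/2$ lie in $I^{i+1}$ and have disjoint interiors. For $i=N-1$ this family defines the bracket, and we choose $a/b=\lambda(g)/\lambda(h)$. For $a=b=1/2$ it is an equivariant map $S^i\to\mathcal C^{i+1}(2)\subset\mathcal C^N(2)$, and it defines $Q_i$.

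For products, put $S=(\sum_j\lambda(h_j)^N)^{1/N}$ and round each $\lambda(h_j)/S$ down to a power of 2. Cubes with these sides have total volume at most 1, so they can be packed dyadically in $I^N$. $\blacksquare$

\subsection{Folding}

Let $M\geq1$ be an integer and $H>0$. We define
$$
\Psi:[-1,2]\times[0,2MH]\to[0,2M]\times[0,H],\qquad(x,y)\mapsto(p,t).
$$
Let $\bar x$ be the point of $[0,1]$ nearest to $x$, and let $\tau(y)$ be the distance from $y$ to $2H\Z$. For $jH\leq y\leq(j+1)H$ put
$$
p=\begin{cases}j+\bar x,&j\text{ even},\\ j+1-\bar x,&j\text{ odd},\end{cases}
$$
and let $t$ be the point of $[H\max(0,-x),\,H\min(1,2-x)]$ nearest to $\tau(y)$. Thus $\Psi$ cuts a path of loops into $2M$ pieces and stacks them, reversing every second piece. Over $[-1,0]$ and $[1,2]$ it cancels neighboring loops in pairs.

On a line $y=jH$ the two formulas for $p$ agree unless $t\in\{0,H\}$. The boundary of the source goes to the boundary of the target. So $\Psi$ induces a continuous map of the spheres obtained by collapsing the boundaries. A point with $p\notin\Z$ and $0<t<H$ has one preimage, at which $\Psi$ preserves orientation, so this map has degree one. We will apply $\Psi$ to two coordinates of a box and leave the others alone. After rescaling all boxes to $I^N$, precomposition with $\Psi$ is a self-map of $\Omega^NY$ homotopic to the identity.

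The next two properties are read off from the formulas. Here $g$ is a map to $Y$ that sends the boundary of its box to $\ast$.

\begin{enumerate}[(F1)]
\item If $g$ is $T$-Lipschitz in $p$ and $w$-Lipschitz in $t$, then $g\Psi$ is $\max(T,Hw)$-Lipschitz in $x$ and $w$-Lipschitz in $y$. Its Lipschitz constants in the other variables do not increase.

\item Say that $g$ has \textit{speed at most $w\chi$} if
$$
|g(p,t)-g(p,t')|\leq w\Big|\int_t^{t'}\chi(p,\cdot)\Big|
$$
for all $p,t,t'$. Suppose this holds, where $\chi\geq0$ is 1-Lipschitz in each variable and vanishes for $t\in\{0,H\}$. Put $\chi'(x,y)=\chi(p,\tau(y))$. Then $g\Psi$ has speed at most $w\chi'$, the function $\chi'$ has the same properties as $\chi$, and
$$
\int\chi'(x,y)\,dy=\sum_{j=0}^{2M-1}\int\chi(p_j,t)\,dt\qquad\text{for some }p_j\in[j,j+1].
$$
\end{enumerate}

\subsection{Iterated operations}

Fix $1\leq i\leq N-2$ and put $n=N-i$. We abbreviate by $(T;w)$ the type with $T$ in the first $i$ places and $w$ in the other $n$. The point of the next proposition is that $T$ is multiplied by a constant independent of the number of operations.

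\begin{prop}\label{fold}
Let $K=2^a\geq2$. If $h$ has type $(T;w)$, then $Q_i^ah$ has type
$$
\big(\kappa(T+K^{2N}w);\ \kappa K^{1/n}w\big).
$$
\end{prop}

\textbf{Proof:} Iterate the family of two half-size cubes from Lemma \ref{easy}. It shows that $Q_i^ah$ comes from the space of unordered configurations of $K$ cubes of side $1/K$ in $I^{i+1}$, labelled by maps of type $(T;w)$. We will deform the map from this space to $\Omega^NY$. Every step depends continuously on the unordered configuration.

Put $2M=K+2$. Rescale the cubes to unit cubes in $[1,K+1]^{i+1}$. Inserting the labels gives a map
$$
g(x,y,z),\qquad x\in[0,2M]^i,\quad y\in[0,2M],\quad z\in I^{n-1}.
$$
It is $T$-Lipschitz in each $x_j$ and $w$-Lipschitz in the other variables. In the variable $y$ it has speed at most $w\chi$, where $\chi(x,y)=\max(0,1-d)$ and $d$ is the distance from $(x,y)$ to the union of the cubes. Define
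$$
m(\chi)=\sum_q\max_{x\in q}\int\chi(x,y)\,dy,
$$
where $q$ runs over the $i$-dimensional lattice cubes in the domain of $x$. Initially $m(\chi)\leq3\cdot5^iK$.

Fold successively in the pairs $(x_1,y),\dots,(x_i,y)$. By (F2), each fold multiplies $m(\chi)$ by at most 3. Keep the names $g$ and $\chi$ for the results. Now $x\in[-1,2]^i$ and $y\in[0,H]$, with $H=(2M)^{i+1}\leq K^{2N}$. By (F1), $g$ is $(T+Hw)$-Lipschitz in each $x_j$. Its speed in $y$ is at most $w\chi$, and $\int\chi(x,y)\,dy\leq\kappa K$ for every $x$.

Next reparametrize $y$. Put $\rho=\chi+1/H$ and $\ell(x)=\int_0^H\rho(x,\cdot)\leq\kappa K$. For $\theta\in I$ define $y(x,\theta)$ by
$$
\int_0^{y(x,\theta)}\rho(x,\cdot)=\theta\,\ell(x).
$$
This reparametrization is linearly homotopic to $y=H\theta$. The map $g(x,y(x,\theta),z)$ is $\kappa Kw$-Lipschitz in $\theta$. Let $x$ and $x'$ differ in one coordinate. Since $\rho$ is 1-Lipschitz in that coordinate,
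$$
\Big|\int_{y(x,\theta)}^{y(x',\theta)}\rho(x',\cdot)\Big|\leq\theta|\ell(x')-\ell(x)|+H|x-x'|\leq2H|x-x'|.
$$
So the reparametrized map is $(T+3Hw)$-Lipschitz in each $x_j$. After rescaling $x$ to $I^i$, it has constants $3(T+3Hw)$ in the $x_j$, $\kappa Kw$ in $\theta$, and $w$ in the $z_j$.

It remains to balance the last $n$ variables. By (F1) with $H=1$, a fold with parameter $M'$ turns a pair of Lipschitz constants $(L_1,L_2)$ on $I^2$ into $(3\max(L_1/2M',L_2),\,2M'L_2)$. Apply this with $M'=\lceil K^{1/n}\rceil$ to $(\theta,z_1),\dots,(\theta,z_{n-1})$. All the last $n$ constants become at most $\kappa K^{1/n}w$. $\blacksquare$

\begin{cor}\label{Qbound}
For all $a\geq0$, $\lambda(Q_i^ah)\leq\kappa(a+1)^\kappa\,2^{a/(N-i)}\lambda(h)$.
\end{cor}

\textbf{Proof:} Let $h$ have type $(L;L)$ and let $a\geq1$. We apply the operations in batches. Put $R_1=a$, and while $R_j>0$ put
$$
b_j=\max\big(1,\lfloor R_j/2N^2\rfloor\big),\qquad R_{j+1}=R_j-b_j.
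$$
Since $b_j\geq R_j/4N^2$, the number $m$ of batches is $O(\log 2a)$. Also $2^{2Nb_j}\leq4^N2^{R_j/n}$.

Let $\kappa_0$ be the constant of Proposition \ref{fold}. After $j$ batches the class has a type $(T_j;w_j)$, with $w_j=\kappa_0^j2^{(a-R_{j+1})/n}L$ and
$$
T_j=\kappa_0(T_{j-1}+2^{2Nb_j}w_{j-1})\leq\kappa_0T_{j-1}+4^N\kappa_0^j\,2^{a/n}L.
$$
Both $T_m$ and $w_m$ are therefore at most $\kappa_0^m(1+4^Nm)2^{a/n}L$. $\blacksquare$

\begin{prop}\label{upper}
For $Y\simeq\Sigma^NX$, every nonzero class $h$ of positive degree satisfies $\lambda(h)\lesssim s(h)$.
\end{prop}

\textbf{Proof:} Elements of $\mathcal V$ have $\lambda\leq\kappa$, so $\lambda(u)\leq\kappa|u|$ for every word, by Lemma \ref{easy}. In a generator $z$ each exponent $a_i$ is at most $N\log s(z)$. Applying Corollary \ref{Qbound} at most $N-2$ times gives $\lambda(z)\lesssim s(z)$. Lemma \ref{easy} then handles monomials and their sums. $\blacksquare$

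\section{Lower bounds}

In this section $N\geq2$. In 5.1 we show that hard cubes can be moved away from certain patterns of points. In 5.2 we describe a basis of cohomology supported on these patterns, and in 5.3 we compare its dual with Cohen's basis.

\subsection{Towers}

\begin{defin}
A tower in $\R^0$ is a point. A \textit{tower of shape} $(r_1,\dots,r_d)$ in $\R^d$ is a disjoint union of $r_d$ sets, each of which is a tower of shape $(r_1,\dots,r_{d-1})$ in a hyperplane $\{x_1=\text{const}\}\cong\R^{d-1}$. The hyperplanes need not be distinct. The \textit{size} of the shape is $\prod_jr_j^{1/j}$.
\end{defin}

A tower in $\R^N$ is thus divided into nested \textit{$d$-blocks} of $k_d=r_1\cdots r_d$ points, and the first $N-d$ coordinates are constant on each $d$-block. Containing a tower of a given shape is a closed condition on $\mathcal F$.

\begin{prop}\label{tower}
Let $L\geq1$, and let $(r_1,\dots,r_N)$ be a shape of size greater than $\kappa L$. There is a homeomorphism $\Phi$ of $\R^N$, isotopic to the identity, that sends no 1-separated subset of $[0,L]^N$ to a tower of this shape.
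\end{prop}

\textbf{Proof:} Put $w_d=\prod_{j\leq d}r_j^{1/j}$. The $w_d$ are nondecreasing, and
\begin{equation}\label{kd}
k_d=w_d\prod_{j<d}\frac{w_d}{w_j}.
\end{equation}
Put $g_d=\delta w_d$, where $\delta=\delta(N)>0$ will be chosen below. Let $\pi_d$ be projection to the last $d$ coordinates.

\textit{Construction.} Fix $1\leq d<N$. On $\R^{d+1}$ consider the linear forms $\ell_1=x_1$ and $\ell_a=x_1+x_a$ for $2\leq a\leq d+1$. Say that $x$ \textit{lies on a $d$-wall} if some $\ell_a(x)$ is within distance 1 of $g_d\Z$. For points in higher dimensions we apply this definition to $\pi_{d+1}x$. If $g_d\leq2$, every point lies on a $d$-wall, and we put $\psi=0$. Otherwise let $\psi$ be a continuous nondecreasing function equal to $j$ on $[jg_d+1,(j+1)g_d-1]$ for every integer $j$. For an integer $M>2L+1$ define
$$
\phi_d(x)=x_1+\sum_{a=1}^{d+1}M^a\psi(\ell_a(x)).
$$
Suppose $\phi_d(x)=\phi_d(x')$. Then:
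\begin{enumerate}[i)]
\item $|x_1-x_1'|\leq\max_{a\geq2}|x_a-x_a'|$. Otherwise all the differences $\ell_a(x)-\ell_a(x')$ would have the same strict sign, and so would $\phi_d(x)-\phi_d(x')$.
\item If $x,x'\in[0,L]^{d+1}$ do not lie on $d$-walls, then $|x-x'|\leq2g_d$. Indeed, the integers $\psi(\ell_a(x))$ are digits of $\phi_d(x)$ in base $M$, so they are the same for $x$ and $x'$.
\end{enumerate}
Put $\Phi=(\phi_{N-1}\pi_N,\ \phi_{N-2}\pi_{N-1},\dots,\ \phi_1\pi_2,\ \pi_1)$. Its $j$-th component depends only on $x_j,\dots,x_N$ and is an increasing homeomorphism in $x_j$. So $\Phi$ is a homeomorphism, and it is linearly isotopic to the identity.

\textit{A covering estimate.} In a cube of side $R\geq1$ in $\R^d$, the points that lie on a $j$-wall for every $j<d$ can be covered by
\begin{equation}\label{cover}
\kappa R\prod_{j<d}(1+R/g_j)
\end{equation}
unit cubes. This follows by induction on $d$. Over a unit cube in $\R^{d-1}$, a point on a $(d-1)$-wall has its first coordinate within distance 2 of one of $d$ arithmetic progressions of difference $g_{d-1}$. A unit cube contains at most $2^d$ points of a 1-separated set, so (\ref{cover}) also bounds the number of such points in a 1-separated set.

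\textit{Counting.} Suppose $P\subset[0,L]^N$ is 1-separated and $\Phi(P)$ is a tower of the given shape. The functions $\phi_d,\dots,\phi_{N-1}$ are constant on each $d$-block of $P$. By i), $\pi_d$ is an isometry on that block.

Say that a point \textit{fails at} $d<N$ if it lies on a $j$-wall for all $j<d$, but not on a $d$-wall. This requires $g_d>2$. By ii), the points of a $d$-block that fail at $d$ project to a 1-separated subset of $\R^d$ of diameter at most $2g_d$. By (\ref{cover}) and (\ref{kd}), their number is at most
$$
\kappa\, g_d\prod_{j<d}\frac{g_d}{g_j}=\kappa\,\delta\,k_d,
$$
where $\kappa$ does not depend on $\delta$. Choose $\delta$ so that $N\kappa\delta\leq1/2$. Then at least half of the points of $P$ never fail. Since $L\leq w_N$, applying (\ref{cover}) to $[0,L]^N$ gives
$$
\frac{k_N}2\leq\kappa L\prod_{j<N}(1+L/g_j)\leq\kappa L\prod_{j<N}\frac{w_N}{w_j}=\kappa L\frac{k_N}{w_N}.
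$$
So $w_N\leq\kappa L$, which contradicts the hypothesis if its constant is large enough. $\blacksquare$

\subsection{Fox--Neuwirth classes}

We recall the cell structure of \cite{FN62,Fu70,GS11}; the discrete labels make no difference to it. The nonempty cells of labelled configurations in $\R^0$ are the elements of $\mathcal V$. A cell in $\R^d$ is a sequence $[e_1|\cdots|e_m]$ of nonempty cells in $\R^{d-1}$. It consists of the configurations that meet exactly $m$ hyperplanes $x_1=t_1<\dots<t_m$, with the $j$-th slice in $e_j$.

Let $B_d$ be the mod 2 cellular complex of Borel--Moore chains, graded by weight and codimension. By Poincar\'e duality, $B_N$ computes $H^*(\mathcal F)$. A cycle in $B_N$ vanishes on any homology class carried by the complement of its closed support. A codimension one face of a cell arises either from a face of one slice or from the merging of two adjacent slices. Hence $B_d$ is the bar construction on $B_{d-1}$, with the shuffle product, and the product of two points in $B_0$ is zero.

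The shuffle product $\odot$ is the pushforward along the finite covering that takes the union of two disjoint configurations. It therefore induces the transfer product of \cite{GSS12}. Deconcatenation is restriction to the configurations that miss $x_1=0$, so it is dual to the Pontryagin product. We give $H_*(\mathcal F)$ the coproduct $\Delta$ dual to $\odot$.

The complex $B_1$ is the shuffle Hopf algebra on $\mathcal V$, with zero differential. Its elements of positive weight have square zero. By Borel's structure theorem \cite{MM65}, it is an exterior algebra on a set $\mathcal A_1$ of elements homogeneous in weight. The \textit{shape} of $\beta\in\mathcal A_1$ is its weight $(r_1)$. Write $\gamma_m(\beta)=[\beta|\cdots|\beta]$, with $m$ entries, and define
$$
\mathcal A_{d+1}=\{\gamma_{2^b}(\beta)\ |\ \beta\in\mathcal A_d,\ b\geq0\}.
$$
The shape of $\gamma_{2^b}(\beta)$ is the shape of $\beta$ followed by $2^b$. Every configuration in the support of an element of $\mathcal A_d$ is a tower of its shape.

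\begin{lema}\label{FN}
The products $\bigodot_{\beta\in\mathcal A_{N-1}}\gamma_{m_\beta}(\beta)$ represent a basis of $H^*(\mathcal F)$. The dual basis consists of the monomials $\prod t_\beta^{m_\beta}$ in primitive classes $t_\beta\in H_*(\mathcal F)$.
\end{lema}

\textbf{Proof:} Suppose that $\mathcal A_d$ consists of cycles of square zero, and that the exterior algebra on $\mathcal A_d$ maps quasi-isomorphically to $B_d$. The bar construction preserves this quasi-isomorphism. The homology of the bar construction on an exterior algebra is the divided power Hopf algebra, represented by the shuffle products of the cycles $\gamma_m(\beta)$. Here
$$
\gamma_m(\beta)\odot\gamma_{m'}(\beta)=\binom{m+m'}{m}\gamma_{m+m'}(\beta),
$$
and the coproduct of $\gamma_m(\beta)$ is $\sum_j\gamma_j(\beta)\otimes\gamma_{m-j}(\beta)$. Mod 2 this algebra is exterior on $\mathcal A_{d+1}$, so the induction continues. Dualize at $d=N-1$. $\blacksquare$

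Let $s(t_\beta)$ be the size of the shape of $\beta$. Define the size of a monomial in the $t_\beta$ by the same formula as in 2.3.

\begin{prop}\label{tlower}
If $h\in F_L$, every nonconstant monomial in the $t_\beta$ that occurs in $h$ has size $\lesssim L$.
\end{prop}

\textbf{Proof:} Suppose $\prod t_\beta^{m_\beta}$ occurs in $h$. Then $\omega=\bigodot\gamma_{m_\beta}(\beta)$ is nonzero on $h$. Sort the $\beta$ with $m_\beta>0$ into groups according to $(r_1',r_2,\dots,r_{N-1})$, where $r_1'$ is $r_1$ rounded down to a power of 2. Fix a group, and let $m$ be the sum of its $m_\beta$. Every configuration in the closed support of $\omega$ contains a tower of shape $(r_1',r_2,\dots,r_{N-1},m)$.

Suppose this shape had size greater than $\kappa L$, and take $\Phi$ from Proposition \ref{tower}. Subsets of 1-separated sets are 1-separated, so $\Phi(\mathcal F_L)$ misses the support of $\omega$. But $\Phi(\mathcal F_L)$ carries $h$, because $\Phi$ is isotopic to the identity. This is a contradiction.

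Thus $m\,s(t_\beta)^N\leq\kappa L^N$ for all $\beta$ in the group. In particular each $r_j$ is at most $\kappa L^j$, so there are at most $\kappa(\log2L)^{N-1}$ groups. Summing over them gives
$$
\sum_\beta m_\beta\,s(t_\beta)^N\leq\kappa L^N(\log2L)^{N-1}.\qquad\blacksquare
$$

\subsection{Comparison of the two bases}

We do not need to compute the pairing between the two bases. The upper bound and a dimension count give enough information.

\begin{lema}\label{change}
Each $t_\beta$ is a sum of classes $z^{2^b}$ of size $\lesssim s(t_\beta)$, where the $z$ are Cohen's generators.
\end{lema}

\textbf{Proof:} We first show that Cohen's generators are primitive. Let $\mathcal F'$ be the configuration space with two copies $v',v''$ of each label. The coproduct $\Delta$ is the composite
$$
H_*(\mathcal F)\to H_*(\mathcal F')\to H_*(\mathcal F\times\mathcal F).
$$
The first map is induced by $v\mapsto v'+v''$ on the free chain algebras of Lemma \ref{labels}. The second is induced by a map of $\mathcal C^N$-spaces. So $\Delta$ commutes with the operations. In $H_*(\mathcal F\times\mathcal F)$ the brackets $[g\otimes1,1\otimes h]$ vanish, since the map $S^{N-1}\times\mathcal F\times\mathcal F\to\mathcal F\times\mathcal F$ defining them is homotopic to the projection. By the additivity formulas in 2.3, the primitives are closed under the bracket and the $Q_i$.

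By Lemma \ref{FN}, the classes $t_\beta^{2^b}$ form a basis of the primitives. Give $t_\beta^{2^b}$ the shape of $\gamma_{2^b}(\beta)$. For $z=Q_1^{a_1}\cdots Q_{N-2}^{a_{N-2}}u$, give $z^{2^b}$ the shape
$$
(|u|,\,2^{a_{N-2}},\dots,\,2^{a_1},\,2^b).
$$
In both cases the size of the class is the size of its shape. The number $n_r$ of words of length $r$ equals the number of elements of $\mathcal A_1$ of weight $r$. Indeed, both satisfy $\prod_r(1+t^r)^{n_r}=(1-|\mathcal V|t)^{-1}$, the former by the Poincar\'e--Birkhoff--Witt theorem. So the two families have equally many members of each shape.

In both families, a class of shape $(r_1,\dots,r_N)$ has weight $k=r_1\cdots r_N$, and its degree in $H_*(\mathcal F)$ is
$$
e=\sum_{d=1}^{N-1}(k-m_d),\qquad m_d=r_{d+1}\cdots r_N.
$$
For $t_\beta^{2^b}$ this is the codimension of the cells of $\gamma_{2^b}(\beta)$. For $z^{2^b}$ it follows by induction, since a word has degree $(N-1)(|u|-1)$, the operation $Q_i$ sends degree $e$ to $2e+i$, and $Q_0$ is squaring. The $z^{2^b}$ are linearly independent, so they too form a basis of the primitives in each weight and degree.

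Fix $k$ and $e$. Then $m_1\geq\dots\geq m_{N-1}$ are powers of 2 with a prescribed sum. The largest is within a factor $N-1$ of that sum, and likewise for the remaining ones. Hence at most $\kappa_1=\kappa_1(N)$ shapes occur in this bidegree.

In this bidegree, let $P_s$ be the span of the $z^{2^b}$ of size at most $s$, and let $P'_s$ be the span of the $t_\beta^{2^b}$ of size at most $s$. They have the same dimension. Proposition \ref{upper}, Corollary \ref{FL} and Proposition \ref{tlower} give
$$
P_s\subset P'_{s^+},\qquad s^+=\kappa s(\log2s)^\kappa.
$$
For $t_\beta$ in this bidegree, put $s_0=s(t_\beta)$ and $s_{j+1}=s_j^+$. For some $j\leq\kappa_1$, no shape in the bidegree has size in $(s_j,s_{j+1}]$. Then $P_{s_j}\subset P'_{s_j}$, and so these spaces are equal. Thus $t_\beta\in P_{s_j}$. Since $j$ is bounded, $s_j\lesssim s_0$. $\blacksquare$

\section{The Lipschitz filtration of homology}

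In 6.1 the two bounds are combined and the rank of the filtration is computed for spheres. In 6.2 we treat relative loop spaces.

\subsection{Iterated loop spaces}

\begin{teor}\label{main}
Let $N\geq1$, and let $X$ be a connected pointed finite simplicial complex. There is a constant $\kappa$ such that every nonzero $h\in\tilde H_*(\Omega^N\Sigma^NX;\mathbb F_2)$ satisfies
$$
\kappa^{-1}s(h)(\log2s(h))^{-\kappa}\ \leq\ \lambda(h)\ \leq\ \kappa\,s(h)(\log2s(h))^\kappa.
$$
The same bounds hold for the least $L$ such that $h$ is represented by little cubes of side $1/L$.
\end{teor}

\textbf{Proof:} By Corollary \ref{FL} the two statements are equivalent. For $N=1$, the space $F_L$ is spanned by the monomials with at most $L$ letters, and the theorem follows.

Let $N\geq2$. The upper bound is Proposition \ref{upper}. Suppose $h\in F_L$. By Proposition \ref{tlower}, $h$ is a sum of monomials in the $t_\beta$ of size $\lesssim L$. Expand each factor by Lemma \ref{change}. This multiplies the size of each factor by at most $\kappa(\log2L)^\kappa$. Since $s^N$ is additive over factors, $h$ is a sum of Cohen's monomials of size $\lesssim L$. Hence $s(h)\lesssim L$. $\blacksquare$

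When $\mathcal V$ has one element, the second statement applies to every mod 2 homology class of every unordered configuration space of $\R^N$. It gives the size of the largest hard cubes that can represent the class.

\begin{cor}\label{weyl}
Let $m>N\geq1$, and let $b(L)$ be the rank of the map
$$
H_*(\Omega^N_LS^m;\mathbb F_2)\to H_*(\Omega^NS^m;\mathbb F_2).
$$
As $L\to\infty$,
$$
\log_2b(L)=(\log_2L)^N+O\big((\log L)^{N-1}\log\log L\big).
$$
\end{cor}

\textbf{Proof:} The generators $z$ are indexed by $(a_1,\dots,a_{N-1})\in\mathbb N^{N-1}$, with $\log s(z)=\sum_ia_i/(N-i)$. Let $S=2^t$ be large. The number $G$ of generators of size at most $S$ is $O(t^{N-1})$. The number of monomials of size at most $S$ lies between
$$
\prod_z\Big(1+\Big\lfloor\frac{S^N}{G\,s(z)^N}\Big\rfloor\Big)\qquad\text{and}\qquad\prod_z\Big(1+\Big\lfloor\frac{S^N}{s(z)^N}\Big\rfloor\Big),
$$
where the products run over these $G$ generators. Its logarithm is therefore
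$$
N\sum_z(t-\log s(z))+O(t^{N-1}\log t).
$$
Compare the sum with an integral, in the variables $v_i=a_i/(N-i)$. Up to $O(t^{N-1})$, the first term is
$$
N\,(N-1)!\int_{v_i\geq0,\ \sum v_i\leq t}\Big(t-\sum_iv_i\Big)\,dv=t^N.
$$
By Theorem \ref{main}, the image in question lies between the spans of the monomials of size at most $S_-$ and at most $S_+$, where $\log S_\pm=\log L+O(\log\log L)$. $\blacksquare$

\subsection{Relative loop spaces}

Let $N\geq2$, and let $X_o$ and $X_c$ be connected pointed finite simplicial complexes. Choose polyhedra $B\simeq\Sigma^{N-1}X_o$ and $Z\simeq\Sigma^NX_c$. The inclusion $\iota:B\hookrightarrow\operatorname{Cone}(B)\vee Z$ is a polyhedral model of the 2-suspension $\Sigma_2^N(X_o,X_c)$ of \cite{Vi18}.

The relative loop space $\Omega^N_{\rm rel}\iota$ consists of the maps $I^N\to\operatorname{Cone}(B)\vee Z$ that send $0\times I^{N-1}$ into $B$ and the other faces to $\ast$. Define $\Omega^N_{{\rm rel},L}\iota$ and $\lambda$ as in 2.1. Restricting to the first face and collapsing the cone give a map
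$$
\Theta:\Omega^N_{\rm rel}\iota\to\Omega^{N-1}B\times\Omega^NZ.
$$
It is a homotopy equivalence, by the fibration $\Omega^N_{\rm rel}\iota\to\Omega^{N-1}B$. So $H_*(\Omega^N_{\rm rel}\iota)$ has a basis of tensor products of monomials. Give $g\otimes g'$ the size $\max(s(g),s(g'))$, where $s(1)=0$ and the two sizes are computed in dimensions $N-1$ and $N$. The size of a class is again the largest size in its expansion.

\begin{teor}\label{rel}
\begin{enumerate}[i)]
\item The inclusion of $\Omega^N_{{\rm rel},L}\iota$ factors up to homotopy, through the approximation map $\alpha^N_2$ of \cite{Vi18}, by way of Swiss-cheese configurations whose sides all have length at least $1/(\kappa L)$.
\item Every nonzero $h\in\tilde H_*(\Omega^N_{\rm rel}\iota;\mathbb F_2)$ satisfies $\lambda(h)\approx s(h)$.
\end{enumerate}
\end{teor}

\textbf{Proof:} The map $\Theta$ multiplies Lipschitz constants by at most $\kappa$. Apply Theorem \ref{approx} to both of its components. Extend the resulting $(N-1)$-cubes to open cubes spanning $[0,1/2]$ in the first coordinate, and compress the $N$-cubes into $[1/2,1]\times I^{N-1}$. On these configurations $\Theta\alpha_2^N$ is homotopic to $\alpha^{N-1}\times\alpha^N$. This proves i).

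For ii), choose a piecewise linear based nullhomotopy of $B$ in its cone. Given $(f,f')\in\Omega^{N-1}B\times\Omega^NZ$, apply the nullhomotopy to $f$ over $[0,1/2]\times I^{N-1}$, and insert $f'$ over $[1/2,1]\times I^{N-1}$. This is a homotopy inverse of $\Theta$, and it takes pairs of $L$-Lipschitz maps to $\kappa L$-Lipschitz maps for $L\geq1$.

Let $U_L$ and $U'_L$ be the images of $H_*(\Omega^{N-1}_LB)$ and $H_*(\Omega^N_LZ)$. By the K\"unneth theorem, the image of $H_*(\Omega^N_{{\rm rel},L}\iota)$ is contained in $U_{\kappa L}\otimes U'_{\kappa L}$, and $U_L\otimes U'_L$ is contained in the image of $H_*(\Omega^N_{{\rm rel},\kappa L}\iota)$. Apply Theorem \ref{main} to both factors. $\blacksquare$

\end{document}
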